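\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\newtheorem{thm}{Theorem}
\newtheorem{Prop}[thm]{Proposition}
\newtheorem{Lem}[thm]{Lemma}

\title{Convergence of elastic contact with a log-correlated surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the obstacle problem for the Riesz kernel $|x|^{-\beta}$, $0<\beta<d$, when the obstacle is a log-correlated Gaussian field cut off at scale $e^{-t}$. For $d=2$ and $\beta=1$, this is the contact of an elastic half-space with a rough surface of Hurst exponent zero. With $\gamma=\sqrt{2(d-\beta)}$, we show that under a fixed load the separation equals $\gamma t-\frac{3}{2\gamma}\log t$ plus a term that converges in probability. The contact pressure converges to the unique solution of a Liouville equation, driven by a derivative chaos measure at the subcritical parameter $\gamma$. We also compute the energy stored in the microscopic contacts and the dimension of the limiting pressure.
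\end{abstract}

\tableofcontents

\section{Introduction and main statement}

When an elastic body is pressed against a rough surface, one would like to know how the separation and the contact pressure depend on the load. The surface is usually modelled by a Gaussian field with Hurst exponent $H$ and a short-distance cutoff. The behavior of the contact as the cutoff is removed is known as the \emph{fractal limit}; see \cite{CDBJ,Barber}. The standard predictions come from the asperity model of Greenwood and Williamson \cite{GW} and from Persson's theory \cite{Persson06,Persson07}. Both are approximations, and their accuracy for load--separation curves has been questioned on numerical grounds \cite{PHC}.

For $H>0$ the surface converges uniformly as the cutoff is removed, and the load--separation curve converges with it. This argument fails at $H=0$, where the surface is log-correlated and has no pointwise limit. The case is a physical one: the capillary waves frozen into a glass surface have this spectrum, and their role in contact was pointed out in \cite{Persson05}. To our knowledge, neither the rate at which the separation diverges nor the existence of a renormalized limit was known. We answer both questions, for every Riesz kernel.

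Fix $d\ge1$ and $D=[0,1]^d$. Let $\varphi$ be a smooth function supported in $B(0,1/2)$ with $\int\varphi^2=1$, and let $\mathcal W$ be a white noise on $\R^d\times\R_+$. The rough surface is the $\star$-scale invariant field
\begin{equation}
X_t(x):=\int_0^t\int_{\R^d}e^{dr/2}\varphi(e^r(x-y))\,\mathcal W(dy,dr).
\end{equation}
Its covariance on $D$ is $\min(t,-\log|x-x'|)+O(1)$.

Fix $\beta\in(0,d)$. For finite measures on $D$, set
\[
U^\mu(x):=\int\frac{\mu(dy)}{|x-y|^\beta},\qquad I(\mu,\nu):=\int U^\mu\,d\nu,\qquad I(\mu):=I(\mu,\mu).
\]
For $h\in C(D)$, let $\mu[h]$ be the nonnegative measure on $D$ that maximizes $\int h\,d\mu-\frac12I(\mu)$. It satisfies $U^{\mu[h]}\ge h$ outside a set of zero capacity, with equality $\mu[h]$-almost everywhere. If $\beta=d-2s$ with $s\le 1$, this is the obstacle problem for $(-\Delta)^s$. If $d=2$ and $\beta=1$, it is the frictionless contact of an elastic half-space with a rigid punch of profile $h$ \cite{Johnson}. In suitable units, $\mu[h]$ is then the pressure, its mass is the load, and $\frac12I(\mu[h])$ is the elastic energy.

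We set
\begin{equation}
\gamma:=\sqrt{2(d-\beta)},\qquad m_t:=\gamma t-\frac{3}{2\gamma}\log t .
\end{equation}
For an integer $A\ge1$ and $k\ge0$, let $\cM^A_k$ be the measure on $D$ with density
\begin{equation}
R^A_k(x):=(A+\gamma k-X_k(x))\,e^{\gamma X_k(x)-\gamma^2k/2}\,\one\{X_r(x)\le \gamma r+A\text{ for all }r\le k\}.
\end{equation}
These measures converge as $k\to\infty$ to a measure $\cM^A$, which increases with $A$ (Lemma~\ref{lem:chaos}). We write $\cM$ for the increasing limit of the $\cM^A$, which is not assumed to be finite. Throughout, $\|\cdot\|$ is the uniform norm on $D$.

\begin{thm}\label{thm:main}
There is a deterministic constant $\fc\in(0,\infty)$, depending only on $d$, $\beta$ and $\varphi$, such that the following holds.
\begin{enumerate}
\item Almost surely, for every $f\in C(D)$, the equation
\begin{equation}\label{eq:liouville}
\mu=\fc\,e^{\gamma(f-U^\mu)}\,\cM
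\end{equation}
has a unique solution $\mu_f$ among measures of finite energy.
\item Let $f_t$ and $f$ be random elements of $C(D)$, possibly depending on the field, with $\|f_t-f\|\to0$ in probability. Then $\mu_t:=\mu[X_t-m_t+f_t]$ converges weakly to $\mu_f$ in probability, and
\begin{equation}\label{eq:energy}
\tfrac12I(\mu_t)\longrightarrow\tfrac12I(\mu_f)+\tfrac1\gamma\,\mu_f(D)\qquad\text{in probability.}
\end{equation}
\item For a load $F>0$, let $a_t(F)$ be the separation, that is, the value of $a$ for which $\mu[X_t+f-a]$ has mass $F$. There is a unique $a(F)\in\R$ with $\mu_{f-a(F)}(D)=F$, and
\begin{equation}
a_t(F)-m_t\longrightarrow a(F)\qquad\text{in probability.}
\end{equation}
The corresponding pressure converges to $\mu_{f-a(F)}$.
\end{enumerate}
Moreover, $\mu_f$ has full support and Hausdorff dimension $\beta$. It is singular with respect to the Gaussian multiplicative chaos of parameter $\gamma$.
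\end{thm}

We record some consequences for the half-space, where $\gamma=\sqrt2$.
\begin{enumerate}
\item The separation is $\sqrt2\,t-\frac{3}{2\sqrt2}\log t+O(1)$ in probability. The highest asperity has height $(2+o(1))t$ \cite{Madaule}. Thus any fixed positive load pushes the body below the highest asperity by a fixed fraction of its height.
\item By \eqref{eq:energy}, the energy stored in the microscopic contacts is asymptotically $F/\sqrt2$. In Persson's theory the ratio of this energy to the load is a length, which for $H>1/2$ is comparable to the root mean square height \cite{Persson07}. At $H=0$ this length converges, although the root mean square height $\sqrt t$ diverges.
\item The limiting pressure is carried by a set of dimension one.
\end{enumerate}
Since $f$ may depend on the field, the theorem applies to a regularization of the planar Gaussian free field (Section~\ref{sec:gff}). We do not treat cutoffs by convolution or the logarithmic kernel $\beta=0$, and $\fc$ is not explicit.

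The closest mathematical results concern the homogenization of obstacle problems. Cioranescu and Murat \cite{CM} showed that many small obstacles produce an additional capacitary term in the limit. For the fractional Laplacian and random obstacles, see \cite{CafM,Focardi,DFZ}. In those works the obstacles are separated into small pieces at one microscopic scale, and their capacities average out by an ergodic theorem. Here the peaks cluster at every scale. As a result, the limiting term is random, singular and exponential in the unknown.

\subsection{Strategy of the proof and comparison with previous works}

\paragraph{The height.} The set where $X_t\approx\alpha t$ has dimension $d-\alpha^2/2$. It should be able to bear a load at bounded energy when this dimension exceeds $\beta$, which suggests the value of $\gamma$. The centering $m_t$ is Bramson's \cite{Bramson}, with $d-\beta$ in place of the dimension.

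\paragraph{Barrier estimates.} We bound capacities by Hausdorff content. This shows that points whose trajectory $r\mapsto X_r(x)$ rises far above the line $m_tr/t$ are negligible, and it gives tightness of the energy.

\paragraph{Blocks.} We cut $D$ into blocks somewhat larger than the cutoff scale and solve a contact problem in each. Splitting a field into a coarse part, a barrier and terminal blocks, with a constant that is approximated and not computed, follows the work on maxima in \cite{Aidekon,BDZ,Madaule}. In our problem exponentially many blocks share the load, and they interact through a kernel of critical strength. The main point is that interactions at intermediate distances are negligible: the distance $e^{-j}$ contributes about $\min(j,t-j)^{-3/2}$.

\paragraph{Concentration.} Given the field up to scale $e^{-k}$, the finer scales have finite range and contribute a variance that is exponentially small in $k$. This mechanism was used for Liouville first passage percolation in \cite{DDDF}, through the Efron--Stein inequality. Our blocks enter additively, so a second moment computation suffices.

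\paragraph{The limit.} The block sums converge to integrals against $\cM^A$. Truncated derivative martingales of this form appear in \cite{BK}, and in \cite{DRSV} at the critical parameter $\sqrt{2d}$. At our smaller parameter they are bounded in $L^2$. Convex duality then matches the upper and lower bounds on the energy and gives \eqref{eq:liouville}.

\section{The field and the variational problem}

The letters $c,C$ denote positive constants that depend on $d,\beta,\varphi$ and on any indicated parameters.

\subsection{Basic properties of $X_t$}

Let $\cF_r$ be generated by the noise up to time $r$. The field is stationary in space, and $X_r(x)$ and $\nabla X_r(x)$ are jointly continuous. For each $x$, the path $X(x):=(X_r(x))_r$ is a standard $(\cF_r)$-Brownian motion. For $j\ge0$, the field $(X_{j+r}-X_j)_r$ is independent of $\cF_j$ and has the law of $(X_r(e^j\,\cdot))_r$. Its restrictions to sets at mutual distance at least $e^{-j}$ are independent.

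A \emph{frozen copy} of $X$ is a field of the form
\[
Z_r(y)=X_{r\wedge T}(x_0)+X_r(y)-X_{r\wedge T}(y),
\]
with $T\ge0$ and $x_0$ deterministic. Each $Z(y)$ is again a standard $(\cF_r)$-Brownian motion, and $T=0$ gives $X$ itself. We measure oscillations by
\[
O_n(x):=e^{-n}\sup\{|\nabla X_r(w)|:\ r\le n,\ |w-x|\le de^{-n}\}.
\]
For a set $\cA$ of paths, or of pairs of paths, $\cA^{+s}$ denotes its closed $s$-neighborhood in the uniform norm. The next lemma, proved in Section~\ref{sec:disc}, replaces cubes by points.

\begin{Lem}[Discretization]\label{lem:disc}
Let $q_1,q_2$ be closed cubes with sides in $[e^{-n}/2,e^{-n}]$, let $Z^1,Z^2$ be frozen copies, and let $\cA$ be a closed set of pairs of paths on $[0,n]$. For all $n'\ge0$ and $x\in\R^d$,
\[
\E\Big[(1+O_{n'}(x))\,\one\{\exists\, y_i\in q_i:\ (Z^1(y_1),Z^2(y_2))\in\cA\}\Big]
\le C\sup_{y_i\in q_i}\Pro\big((Z^1(y_1),Z^2(y_2))\in\cA^{+2}\big).
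\]
\end{Lem}
Taking $\cA$ to depend on one coordinate gives the same bound for a single cube. Deterministic drifts can be absorbed into $\cA$.

\subsection{Brownian estimates}

Let $W$ be a standard Brownian motion, and let $p^a_n(z,y)$ be its transition density when killed at level $a$. By reflection, for $z,y<a$,
\begin{equation}\label{eq:refl}
p_n^a(z,y)\le\sqrt{2/\pi}\,(a-z)(a-y)\,n^{-3/2},
\end{equation}
and the ratio of the two sides tends to one locally uniformly as $n\to\infty$. In particular, for $u,n\ge0$,
\begin{equation}\label{eq:ballot}
\Pro_z\Big(\max_{[0,n]}W\le a,\ W_n\in[a-u-1,a-u]\Big)\le C(1+a-z)(1+u)(1+n)^{-3/2}.
\end{equation}
Put $\rho_n(r):=1+\min(r,n-r)$ and $K:=8/\gamma$. We need the following version of a classical estimate for curved barriers.

\begin{Lem}\label{lem:curved}
Let $b\ge1$ and $u,n\ge0$. Let $\mathcal B$ be the event that $W_r\le b+K\log\rho_n(r)$ for all $r\le n$ and $W_n\in[b-u-1,b-u]$. Then $\Pro(\mathcal B)\le Cb(1+u)(1+n)^{-3/2}$. For $s\ge1$, the probability of $\mathcal B\cap\{\max_{[0,n]}W\ge b+s\}$ satisfies the same bound with an additional factor $e^{-s/(4K)}$.
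\end{Lem}

\begin{proof}
By \eqref{eq:ballot} with $a=b+1$, it suffices to prove the second claim. The maximum $m$ of $W$ on $[0,n]$, the time $\tau$ at which it is attained, and $y=W_n$ have joint density
\[
2h_m(\tau)h_{m-y}(n-\tau),\qquad h_m(\tau):=m(2\pi\tau^3)^{-1/2}e^{-m^2/(2\tau)};
\]
see \cite[Section 2.8]{KS}. For $m\ge1$ we have $h_m(\tau)\le Cm(1+\tau)^{-3/2}$. On our event, $b+s\le m\le b+K\log\rho_n(\tau)$. Integrating over $m$ and $y$ gives the bound
\[
Cb(1+u)(1+n)^{-3/2}\int_0^n\one\{\rho_n(\tau)\ge e^{s/K}\}\,(1+\log\rho_n(\tau))^3\rho_n(\tau)^{-3/2}\,d\tau .
\]
The integral is at most $Ce^{-s/(4K)}$.
\end{proof}

Set $\lambda:=m_t/t$ and $Y_r(x):=X_r(x)-\lambda r$, so that $Y_t=X_t-m_t$. We take $t$ so large that $\gamma/2\le\lambda\le\gamma$. If $Z$ is a Brownian motion with drift $-\lambda$ started at $z$, and $\Phi\ge 0$ is a functional of the path on $[0,n]$, then Girsanov's formula gives
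\begin{equation}\label{eq:girs}
\E\,\Phi(Z)=e^{-\lambda^2n/2}\,\E_z\big[\Phi(W)e^{-\lambda(W_n-z)}\big].
\end{equation}
We have $\lambda^2/2=d-\beta-\frac{3\log t}{2t}+\frac{9\log^2t}{8\gamma^2t^2}$, and $t^{n/t}\le1+n$ for $n\le t$ by convexity. Hence
\begin{equation}\label{eq:tilt}
e^{(d-\beta-\lambda^2/2)n}\le t^{3n/(2t)}\le(1+n)^{3/2}\qquad(0\le n\le t).
\end{equation}
The left side is asymptotic to $t^{3/2}$ as $t\to\infty$ with $t-n$ fixed.

For $a\ge1$ and $b\ge0$, let $\cA_{a,b}$ be the set of paths $Z$ on $[0,t]$ with $\max Z\le a$ and $Z_t\ge-b$.

\begin{Lem}[One- and two-point bounds]\label{lem:two}
Let $Z,Z'$ be $(\cF_r)$-Brownian motions with drift $-\lambda$, started at $0$. Suppose that their increments after time $j\in[0,t]$ are conditionally independent given $\cF_j$. Then
\[
\Pro(Z\in\cA_{a,b})\le C_b\,a^2e^{-(d-\beta)t},\qquad
\Pro(Z,Z'\in\cA_{a,b})\le C_b\,e^{2\gamma a}\rho_t(j)^{-3/2}e^{-(d-\beta)(2t-j)}.
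\]
\end{Lem}

\begin{proof}
Let $\pi_j:=\Pro(Z\in\cA_{a,b}\mid\cF_j)$ and $\theta:=t^{3(t-j)/(2t)}(1+t-j)^{-3/2}$, so that $\theta\le1$. By \eqref{eq:ballot}, \eqref{eq:girs} and \eqref{eq:tilt},
\[
\pi_j\le C_b\,a\,\theta\,e^{-(d-\beta)(t-j)}(1+a-Z_j)\,e^{\lambda Z_j}\,\one\{\max\nolimits_{[0,j]}Z\le a\}.
\]
Taking $j=0$ gives the first bound. By conditional independence and Cauchy--Schwarz, the second probability is at most $\E\pi_j^2$. Applying the same three displays on $[0,j]$, we get
\[
\E\pi_j^2\le C_b\,a^3e^{\lambda a}\,\theta^2\,t^{3j/(2t)}(1+j)^{-3/2}e^{-(d-\beta)(2t-j)}.
\]
Finally, $\theta\,t^{3j/(2t)}(1+j)^{-3/2}=t^{3/2}(1+t-j)^{-3/2}(1+j)^{-3/2}\le C\rho_t(j)^{-3/2}$.
\end{proof}

\subsection{The variational problem}

We approximate the Riesz kernel from below by
\[
G_\sigma(x):=\Gamma(\beta/2)^{-1}\int_0^\sigma v^{\beta/2-1}e^{-v|x|^2}\,dv ,
\]
and we write $U^\mu_\sigma$ and $I_\sigma$ for the corresponding potential and energy. The kernels $G_\sigma$ are continuous, nonnegative and positive definite, and they increase to $|x|^{-\beta}$. On differences of measures of finite energy, $I=\sup_\sigma I_\sigma$ is a strictly positive definite quadratic form (see also \cite{Landkof}).

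For a continuous function $h$ and a bounded Borel set $E$, define
\[
V(h,E):=\sup\Big\{\int h\,d\mu-\tfrac12I(\mu):\ \mu\ge0\text{ is carried by }E\Big\},\qquad V_t(f):=V(Y_t+f,D).
\]
Let $\cH(E)$ be the infimum of $\sum_i(\diam E_i)^\beta$ over countable covers of $E$. We will only bound $\cH$ through explicit covers, so its measurability plays no role.

\begin{Lem}\label{lem:var}
\begin{enumerate}
\item We have $V(h,E\cup E')\le V(h,E)+V(h,E')$ and $V(h,E)=V(h,E\cap\{h\ge0\})$.
\item We have $V(h,E)^{1/2}\le\sum_{i\ge0}\cH(E\cap\{h\ge i\})^{1/2}$. If $h\le a$ on $E$, then $V(h,E)\le a^2\cH(E\cap\{h\ge0\})$.
\item If $E$ is compact, there is a unique maximizer $\mu$. It is carried by $\{h\ge0\}$, it satisfies $V(h,E)=\frac12I(\mu)$, and $\mu(q)\le(\diam q)^\beta\max_Eh_+$ for every cube $q$.
\end{enumerate}
\end{Lem}

\begin{proof}
The first item follows from positivity of the kernel. For a disjoint cover $(E_i)$ of a set $E'$, we have $I(\mu)\ge\sum_i\mu(E_i)^2(\diam E_i)^{-\beta}$. Cauchy--Schwarz then gives $\mu(E')\le(I(\mu)\cH(E'))^{1/2}$. The second item follows on bounding $h$ by $\sum_{i\ge0}\one\{h\ge i\}$, or by $a\one\{h\ge0\}$, and optimizing over the value of $I(\mu)$.

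In the third item, existence follows from $I(\mu)\ge c_E\,\mu(E)^2$, weak compactness and lower semicontinuity of $I$. Uniqueness follows from strict convexity. Perturbing $\mu$ to $(1+\eps\one_B)\mu$ shows that $U^\mu=h$ holds $\mu$-almost everywhere. This implies the remaining claims, since $U^\mu\ge\mu(q)(\diam q)^{-\beta}$ on $q$.
\end{proof}

\section{Barrier estimates and tightness}

Let $B_A:=\{x\in D:\ \max_{r\le t}Y_r(x)\ge A\}$.

\begin{Prop}\label{prop:barrier}
For $f\in C(D)$ and $A\ge1$, we have $\E\,V(Y_t+f,B_A)\le C_fe^{-cA}$ uniformly in large $t$. The variables $V_t(f)$ are uniformly integrable, and $\liminf_{t\to\infty}\E V_t(1)>0$.
\end{Prop}

\begin{proof}
\textit{Step 1:} Crossing a curved barrier. For $a\ge1$, let $E^a$ be the set of $x\in D$ such that $Y_r(x)\ge a+K\log\rho_t(r)$ for some $r\le t$. We claim that
\begin{equation}\label{eq:content1}
\E\cH(E^a)\le Ce^{-\gamma a/4}.
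\end{equation}
Take $n>0$ with $t-n$ a nonnegative integer, and put $n^-:=(n-1)_+$ and $b:=a+K\log\rho_t(n)$. For $r\le n^-$ we have $\rho_t(r)\le2\rho_t(n)\rho_{n^-}(r)$. So if the first crossing at $x$ occurs in $[n^-,n]$, then
\[
Y_r(x)\le b+C+K\log\rho_{n^-}(r)\quad\text{for } r\le n^-,\qquad \max_{[n^-,n]}Y(x)\ge b-C .
\]
Cover these points by grid cubes of side $e^{-n}$. Apply Lemma~\ref{lem:disc}, then \eqref{eq:girs} and \eqref{eq:tilt}. Decompose according to the distance $u$ from $W_{n^-}$ to the barrier, using Lemma~\ref{lem:curved} before time $n^-$ and a Gaussian tail bound afterwards. The expected cost of the cover is at most
\[
C(1+n)^{3/2}\sum_{u\ge0}b(1+u)(1+n)^{-3/2}e^{-\lambda(b-u)}e^{-cu^2}\le Cbe^{-\lambda b}\le Ce^{-\gamma a/4}\rho_t(n)^{-2}.
\]
Summing over $n$ proves \eqref{eq:content1}.

\textit{Step 2:} Crossing the straight barrier. We claim that for $b\ge0$,
\begin{equation}\label{eq:content2}
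\E\cH(B_A\cap\{Y_t\ge-b\})\le C_be^{-cA}.
\end{equation}
Since $\cH(D)\le C$, we may assume that $A\ge20$. Step 1 handles the points of $E^{A/2}$. We cover the other points by cubes of side $e^{-t}$. By Lemma~\ref{lem:disc}, \eqref{eq:girs} and \eqref{eq:tilt}, the expected cost is at most
\[
C(1+t)^{3/2}\,\E\big[e^{-\lambda W_t};\ W\le A/2+2+K\log\rho_t\text{ on }[0,t],\ \max\nolimits_{[0,t]}W\ge A-2,\ W_t\ge-b-2\big].
\]
Lemma~\ref{lem:curved} with $s=A/2-4$ bounds this by $C_bA^2e^{-A/(8K)}$.

\textit{Step 3:} Upper bound. For $i\ge0$, the set $\{Y_t+f\ge i\}\cap D$ lies in $B_{i-\|f\|}\cap\{Y_t\ge-\|f\|\}$. By \eqref{eq:content2}, its intersection with $B_A$ has expected content at most $C_fe^{-c\max(A,i)}$. Lemma~\ref{lem:var} and Minkowski's inequality give the first assertion. Lemma~\ref{lem:var} also gives
\[
V_t(f)\le V(Y_t+f,B_A)+C(A+\|f\|)^2
\]
for every $A$, and uniform integrability follows.

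\textit{Step 4:} Lower bound. Let $\nu$ have density $e^{(d-\beta)t}\one\{Y(x)\in\cA_{1,0}\}$ on $D$. By \eqref{eq:girs} and the asymptotics in \eqref{eq:refl} and \eqref{eq:tilt}, $\E\nu(D)$ converges to a positive limit. Lemma~\ref{lem:two}, with $j=\min(t,\log_+\frac1{|x-y|})$, gives
\[
\E I(\nu)\le C+C\int_0^t\rho_t(j)^{-3/2}\,dj\le C.
\]
Now $V_t(1)\ge\eps\nu(D)-\frac{\eps^2}2I(\nu)$ for every $\eps>0$. We take expectations and choose $\eps$ small.
\end{proof}

\section{The limiting equation}

\subsection{The derivative chaos}

\begin{Lem}\label{lem:chaos}
The measures $\cM^A_k$ converge weakly almost surely as $k\to\infty$, and their integrals against continuous functions converge in $L^2$. The limit $\cM^A$ increases with $A$, and it satisfies $\E\cM^A(D)=A$ and $\E I(\cM^A)<\infty$. Almost surely, $\cM$ charges every nonempty open subset of $D$, and for $\cM$-almost every $x$,
\begin{equation}\label{eq:thick}
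\sup_r\,(X_r(x)-\gamma r)<\infty,\qquad X_r(x)/r\to\gamma .
\end{equation}
\end{Lem}

\begin{proof}
For each $x$, $R^A_k(x)$ is a nonnegative martingale of mean $A$, and it increases with $A$. Let $j=\log_+\frac1{|x-y|}$. By conditional independence after time $j$, Cauchy--Schwarz, Girsanov's formula and \eqref{eq:ballot},
\[
\E[R^A_k(x)R^A_k(y)]=\E[R^A_{k\wedge j}(x)R^A_{k\wedge j}(y)]\le\E[R^A_j(x)^2]\le C_A\,e^{\gamma^2j/2}(1+j)^{-3/2}.
\]
Since $\beta+\gamma^2/2=d$, this gives $\sup_k\E I(\cM^A_k)<\infty$. In particular, the total masses are bounded in $L^2$. Martingale convergence and Fatou's lemma prove the first two sentences.

The restriction of $\Pro(d\omega)\cM^A(dx)$ to $\cF_k\otimes\mathcal B(D)$ is $\Pro(d\omega)\cM^A_k(dx)$. Under this measure, once normalized, $A+\gamma r-X_r(x)$ is therefore a three-dimensional Bessel process. This proves \eqref{eq:thick}.

Finally, let $\cM^{(j)}$ be constructed like $\cM^1$, but from the field $X_{j+\cdot}-X_j$. If $A\ge1+\sup_{r\le j,\,x\in D}(X_r(x)-\gamma r)$, a comparison of densities gives $\cM^A\ge e^{\gamma X_j-\gamma^2j/2}\cM^{(j)}$. A given open set contains a number tending to infinity with $j$ of cubes of side $e^{-j}$ at mutual distance at least $e^{-j}$. The measure $\cM^{(j)}$ charges these cubes independently, each with probability $\Pro(\cM^1(D)>0)>0$. Hence $\cM$ charges the open set almost surely.
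\end{proof}

\subsection{Existence and uniqueness}

In this subsection we fix a realization of $(\cM^A)_A$ and an arbitrary constant $\fc>0$. For $f\in C(D)$ and a measure $\nu$ with bounded density with respect to $\cM^A$, set
\begin{equation}
J^A_f(\nu):=\int f\,d\nu-\frac12I(\nu)+\frac1\gamma\int\Big(1-\log\frac{d\nu}{\fc\,d\cM^A}\Big)d\nu .
\end{equation}
Let $\cV^A(f):=\sup_\nu J^A_f(\nu)$ and $\cV(f):=\sup_A\cV^A(f)$. These functions are convex, nondecreasing and nonnegative.

\begin{Lem}\label{lem:finiteA}
The supremum $\cV^A(f)$ is attained at a measure $\mu^A$ such that
\[
\mu^A=\fc\,e^{\gamma(f-U^{\mu^A})}\cM^A,\qquad \cV^A(f)=\tfrac12I(\mu^A)+\tfrac1\gamma\mu^A(D).
\]
For $\nu$ as above and $\vartheta:=d\nu/d\mu^A$,
\begin{equation}\label{eq:deficit}
\cV^A(f)-J^A_f(\nu)=\frac12I(\nu-\mu^A)+\frac1\gamma\int(\vartheta\log\vartheta-\vartheta+1)\,d\mu^A .
\end{equation}
\end{Lem}

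\begin{proof}
Consider the closed convex subset $\{0\le\varrho\le\fc e^{\gamma\|f\|}\}$ of $L^1(\cM^A)$. Since $I(\cM^A)<\infty$, the map $\varrho\mapsto U^{\varrho\cM^A}$ is on this set a uniform limit, in $L^1(\cM^A)$, of the maps $\varrho\mapsto U_\sigma^{\varrho\cM^A}$. It is therefore continuous and has relatively compact range. Schauder's theorem gives a fixed point of $\varrho\mapsto\fc\exp(\gamma(f-U^{\varrho\cM^A}))$, and this defines $\mu^A$.

Substituting $\log\frac{d\nu}{\fc\,d\cM^A}=\log\vartheta+\gamma(f-U^{\mu^A})$ in $J^A_f(\nu)$ gives \eqref{eq:deficit}, with $\frac12I(\mu^A)+\frac1\gamma\mu^A(D)$ in place of $\cV^A(f)$. The right side of \eqref{eq:deficit} is nonnegative and vanishes at $\nu=\mu^A$. This identifies the supremum.
\end{proof}

\begin{Lem}\label{lem:limit}
Suppose that $\cV(0)<\infty$. Then for every $f\in C(D)$, equation \eqref{eq:liouville} has a unique solution $\mu_f$ of finite energy. This solution is equivalent to $\cM$, and $\cV(f)=\frac12I(\mu_f)+\frac1\gamma\mu_f(D)$. For $\phi\in C(D)$,
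\begin{equation}\label{eq:deriv}
\int\phi\,d\mu_f\le\cV(f+\phi)-\cV(f)\le\frac1\gamma\int(e^{\gamma\phi}-1)\,d\mu_f .
\end{equation}
\end{Lem}

\begin{proof}
\textit{Step 1:} Finiteness. We first check \eqref{eq:deriv} for $\cV^A$ and $\mu^A$. The lower bound follows by testing $J^A_{f+\phi}$ with $\mu^A$. The upper bound follows from \eqref{eq:deficit} and the inequality $\gamma\phi\vartheta-(\vartheta\log\vartheta-\vartheta+1)\le e^{\gamma\phi}-1$. Since $\mu^A(D)\le\gamma\cV^A(f)$, we get $\cV^A(\phi)\le e^{\gamma\|\phi\|}\cV^A(0)$. Hence $\cV$ is finite everywhere.

\textit{Step 2:} Existence. For $A\le A'$, we have $J^{A'}_f(\mu^A)\ge J^A_f(\mu^A)=\cV^A(f)$. Apply \eqref{eq:deficit} at level $A'$, together with $\vartheta\log\vartheta-\vartheta+1\ge(\sqrt\vartheta-1)^2$. This shows that $(\mu^A)$ is Cauchy both in energy and in Hellinger distance. It therefore converges in total variation to a measure $\mu$ of finite energy. Since $I=\sup_\sigma I_\sigma$, we also have $I(\mu^A-\mu)\to0$. The formula for $\cV(f)$ and the bounds \eqref{eq:deriv} pass to the limit.

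For each $B$, Cauchy--Schwarz for $I$ gives
\[
\int|U^{\mu^A}-U^\mu|\,d\cM^B\le I(\mu^A-\mu)^{1/2}I(\cM^B)^{1/2}\to0 .
\]
Let $\Lambda:=\sum_B2^{-B}\cM^B/(1+\cM^B(D))$. Along a subsequence, $U^{\mu^A}\to U^\mu<\infty$ and $d\mu^A/d\Lambda\to d\mu/d\Lambda$ hold $\Lambda$-almost everywhere. Moreover, $d\cM^A/d\Lambda$ increases to a density of $\cM$. Passing to the limit in the equation for $\mu^A$ gives \eqref{eq:liouville}. The density $\fc e^{\gamma(f-U^\mu)}$ is positive $\cM$-almost everywhere, so $\mu$ is equivalent to $\cM$.

\textit{Step 3:} Uniqueness. If $\mu$ and $\mu'$ are two solutions, then
\begin{equation}\label{eq:unique}
I(\mu-\mu')=\fc\int(U^\mu-U^{\mu'})\big(e^{-\gamma U^\mu}-e^{-\gamma U^{\mu'}}\big)e^{\gamma f}\,d\cM\le0,
\end{equation}
so $\mu=\mu'$.
\end{proof}

\section{Convergence}

Throughout this section $\ell$ is a large integer, and $t\to\infty$ before $\ell\to\infty$. We set
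\[
T:=t-\ell,\qquad L:=\log\log\ell,\qquad\delta:=e^{-T}/\ell .
\]

\subsection{Blocks and cells}

The \emph{blocks} are the closed cubes $Q$ of the grid $\delta\mathbb Z^d$ that meet $D$, and $x_Q$ is the center of $Q$. Each block is cut into equal closed \emph{cells} with side in $[e^{-t}/2,e^{-t}]$. For $x\in Q$, let
\[
Y^Q_r(x):=Y_{r\wedge T}(x_Q)+Y_r(x)-Y_{r\wedge T}(x).
\]
This is a frozen copy of $X$ with drift $-\lambda$. We call $x\in Q$ \emph{regular} if
\[
Q\subset D,\qquad O_T(x_Q)\le\sqrt\ell,\qquad \operatorname{dist}(x,\partial Q)\ge\delta/\ell .
\]
At a regular point,
\begin{equation}\label{eq:flat}
\max_{r\le t}|Y_r(x)-Y^Q_r(x)|\le\sqrt{d/\ell}.
\end{equation}

Fix $b\ge0$, and let $Z$ denote either $Y$ on every block or $Y^Q$ on each block $Q$. A cell is \emph{occupied} if it contains a point $x$ with $Z(x)\in\cA_{2L,b}$. It is \emph{exceptional} if there is such a point which is not regular, or for which $Z_T(x)\notin[-\ell/2,-2\ell^{1/4}]$.

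\begin{Lem}\label{lem:cells}
There is $C=C_b$ such that the following holds for $\ell$ large and $t$ large in terms of $\ell$.
\begin{enumerate}
\item The expected number of occupied cells is at most $(\log\ell)^Ce^{\beta t}$. The expected number of exceptional cells is at most $(\log\ell)^C\ell^{-1/2}e^{\beta t}$.
\item For $0\le j\le t$, the expected number of pairs of occupied cells whose centers are at a distance in $[e^{-j-1},e^{-j}]$ is at most
\[
(\log\ell)^C\rho_t(j)^{-3/2}e^{\beta(2t-j)}.
\]
For $j=t$, the same bound holds for all pairs at distance at most $e^{-t}$.
\end{enumerate}
\end{Lem}

\begin{proof}
There are at most $Ce^{dt}$ cells. By Lemmas~\ref{lem:disc} and \ref{lem:two}, each is occupied with probability at most $CL^2e^{-(d-\beta)t}$. The weight $1+O_T(x_Q)$ in Lemma~\ref{lem:disc} gains a factor $\ell^{-1/2}$ on the event $O_T(x_Q)>\sqrt\ell$. The other two regularity conditions can fail only in a fraction $C/\ell$ of the cells.

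It remains to consider the condition on $Z_T$. By Lemma~\ref{lem:disc}, \eqref{eq:girs} and \eqref{eq:tilt}, we must bound
\[
t^{3/2}\,\Pro\big(W\in\cA_{2L+2,b+2},\ W_T\notin(-\ell/2+2,-2\ell^{1/4}-2)\big).
\]
Decompose according to $u=\lfloor 2L+2-W_T\rfloor$, and use \eqref{eq:ballot} on $[0,T]$. On $[T,t]$, use \eqref{eq:ballot} when $u$ is small and a Gaussian tail bound when $u$ is large. We obtain
\[
C\sum_{u\le3\ell^{1/4}}L^3(1+u)^2\ell^{-3/2}+C\sum_{u\ge\ell/3}Lu\,e^{-cu^2/\ell}\le CL^3\ell^{-3/4}.
\]
This proves the first item.

In the second item there are at most $Ce^{d(2t-j)}$ pairs of cells. Suppose that $j\le t-C$ and take a point in each cell of a pair. These points are at distance at least $e^{-j-2}$. If $j+3<T$, the centers of their blocks are at distance at least $e^{-j-3}$. In either case the two paths have conditionally independent increments after time $j+3$. If $j>t-C$, we use the time $t$, for which this condition is empty. Lemmas~\ref{lem:disc} and \ref{lem:two} now give the claim, since $e^{CL}=(\log\ell)^C$.
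\end{proof}

\subsection{Local problems and concentration of their sum}

For $r\in[0,\ell]$, let $\xi_r(x):=X_{T+r}(x)-X_T(x)-\gamma r$. Let $\Delta:=[-\ell,-\ell^{1/4}]$. For a block $Q$ and $y\in\Delta$, define
\[
E_Q(y):=\{x\in Q:\ y+\xi_r(x)\le L\text{ for all }r\le\ell\},\qquad\Psi_Q(y):=V(y+\xi_\ell,E_Q(y)).
\]
Let $\mu_Q^y$ be the maximizer and $\Theta_Q(y)$ its mass. For $y\notin\Delta$ we set all three quantities to zero. They are measurable in $(y,\xi)$, because the value is upper semicontinuous for $y\in\Delta$ and the maximizer is unique.

By scaling, $(\Psi_Q(y),\Theta_Q(y))$ has the law of $e^{-\beta T}(\Psi(y),\Theta(y))$. Here $\Psi$ and $\Theta$ are defined from $X_r-\gamma r$ on a cube of side $1/\ell$. They are bounded and do not depend on $t$. Set
\begin{equation}
\fc_\ell:=\gamma\sqrt{\tfrac2\pi}\,\ell^d\int_\Delta|y|e^{-\gamma y}\,\E\Psi(y)\,dy,\qquad
\fc'_\ell:=\sqrt{\tfrac2\pi}\,\ell^d\int_\Delta|y|e^{-\gamma y}\,\E\Theta(y)\,dy .
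\end{equation}

Now fix an integer $A\ge1$ and a deterministic $g\in C(D)$. Call $Q$ \emph{good} if $Q\subset D$ and $\max_{r\le T}Y_r(x_Q)\le A$. For a good block, put $y_Q:=Y_T(x_Q)+g(x_Q)$ and $\mu_Q:=\mu_Q^{y_Q}$. Define
\[
S:=\sum_{Q\text{ good}}\Psi_Q(y_Q),\qquad\hat\mu:=\sum_{Q\text{ good}}\mu_Q .
\]
For $x\in Q$ and $r\le\ell$,
\begin{equation}\label{eq:concat}
Y^Q_{T+r}(x)=y_Q+\xi_r(x)-g(x_Q)+(\gamma-\lambda)r .
\end{equation}
We take $\ell$ so large that $L\ge A+\|g\|+1$, and then $t$ so large that $(\gamma-\lambda)\ell\le1$. If $Q$ is good, Lemma~\ref{lem:var} and \eqref{eq:concat} show that $Y^Q(x)\in\cA_{2L,\|g\|}$ for $\mu_Q$-almost every $x$. Hence, with $Z=Y^Q$ and $b=\|g\|$,
\begin{equation}\label{eq:dom}
\mu_Q(q)\le CLe^{-\beta t}\,\one\{q\text{ is occupied}\}\ \text{ for each cell }q\subset Q,\qquad \Psi_Q(y_Q)\le L\,\Theta_Q(y_Q).
\end{equation}

\begin{Prop}\label{prop:lln}
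For each large $\ell$, there are deterministic continuous functions on $D$,
\[
w_\ell=(1+O(\ell^{-1/4}))\frac{\fc_\ell}\gamma e^{\gamma g},\qquad w'_\ell=(1+O(\ell^{-1/4}))\,\fc'_\ell\,e^{\gamma g},
\]
such that $S\to\int w_\ell\,d\cM^A$ and $\hat\mu\to w'_\ell\cM^A$ in probability as $t\to\infty$. The implied constants depend only on $A$ and $\|g\|$.
\end{Prop}

\begin{proof}
Fix $\phi\in C(D)$ and consider $\Sigma:=\sum_{Q\text{ good}}\phi(x_Q)\Psi_Q(y_Q)$.

\textit{Step 1:} Conditional mean. Fix $k$ and a block $Q\subset D$, and write $z=Y_k(x_Q)$. The field $\xi$ is independent of $\cF_T$. By \eqref{eq:girs}, the conditional mean of $\one\{Q\text{ good}\}\Psi_Q(y_Q)$ given $\cF_k$ is
\[
\one\{\max\nolimits_{r\le k}Y_r(x_Q)\le A\}\,e^{-\beta T-\lambda^2(T-k)/2}\int p^A_{T-k}(z,y)\,e^{-\lambda(y-z)}\,\E\Psi(y+g(x_Q))\,dy .
\]
The integral is over a compact subset of $(-\infty,A)$. Divide by the volume $\delta^d=\ell^{-d}e^{-dT}$, and use the asymptotics in \eqref{eq:refl} and \eqref{eq:tilt}. By dominated convergence and stationarity, the result differs from $R^A_k(x_Q)w_\ell(x_Q)$ by a term that tends to zero in $L^1$, uniformly in $Q$. Here
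\[
w_\ell(x):=\sqrt{\tfrac2\pi}\,\ell^d\,e^{\gamma g(x)}\int_\Delta(A+g(x)+|y|)\,e^{-\gamma y}\,\E\Psi(y)\,dy .
\]
This function has the stated form because $|y|\ge\ell^{1/4}$ on $\Delta$. The map $x\mapsto R^A_k(x)$ is uniformly continuous in $L^1(\Pro)$, so the Riemann sums converge. Thus $\E(\Sigma\mid\cF_k)\to\int\phi w_\ell\,d\cM^A_k$ in $L^1$.

\textit{Step 2:} Conditional variance. Given $\cF_k$, the terms of two blocks are independent if their centers are more than $2e^{-k}$ apart. We bound the other covariances by \eqref{eq:dom} and the second item of Lemma~\ref{lem:cells}. This gives
\[
\limsup_{t\to\infty}\E\operatorname{Var}(\Sigma\mid\cF_k)\le C_{\ell,g,\phi}\sum_{j\ge k-2}e^{-\beta j}\le C_{\ell,g,\phi}\,e^{-\beta k}.
\]

\textit{Step 3:} Conclusion. Letting $k\to\infty$ and using Lemma~\ref{lem:chaos}, we get $\Sigma\to\int\phi w_\ell\,d\cM^A$ in probability. The choice $\phi=1$ gives the claim for $S$. The same argument with $\Theta$ in place of $\Psi$ defines $w'_\ell$ and gives the claim for $\hat\mu$, since $\phi$ is uniformly continuous and $\E\hat\mu(D)$ is bounded in $t$.
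\end{proof}

\subsection{Lower and upper bounds on the energy}

Choose a sequence of values of $\ell$ along which $(\fc_\ell,\fc'_\ell)$ converges to some $(\fc,\fc')\in[0,\infty]^2$. From now on $\ell$ runs through this sequence. We write $R\le R'+o(1)$ if
\[
\lim_{\ell\to\infty}\limsup_{t\to\infty}\Pro(R>R'+\eta)=0\qquad\text{for every }\eta>0 .
\]
In this subsection, $f$ and $g$ are deterministic.

\begin{Prop}[Lower bound]\label{prop:lower}
For $f,g\in C(D)$, $A\ge1$ and deterministic $\eps_\ell\in(0,1]$,
\[
V_t(f)\ge\eps_\ell\int\big(w_\ell+(f-g)w'_\ell\big)\,d\cM^A-\frac{\eps_\ell^2}2I(w'_\ell\cM^A)-o(1).
\]
\end{Prop}

\begin{proof}
Let $\mu'$ be obtained from $\hat\mu$ by restricting each $\mu_Q$ to the regular points of $Q$. By \eqref{eq:dom} and Lemma~\ref{lem:cells},
\begin{equation}\label{eq:mass}
\E\hat\mu(D)\le(\log\ell)^C,\qquad\E(\hat\mu-\mu')(D)\le(\log\ell)^C\ell^{-1/2}.
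\end{equation}

\textit{Step 1:} Linear term. Let $x$ be a regular point of a good block $Q$. By \eqref{eq:flat} and \eqref{eq:concat}, for large $t$ we have $Y_t(x)\ge y_Q+\xi_\ell(x)-g(x)-C\ell^{-1/2}$. Also, $y_Q+\xi_\ell\le L$ on the support of $\mu_Q$. Together with \eqref{eq:mass}, this gives
\[
\int(Y_t+f)\,d\mu'\ge\sum_{Q\text{ good}}\int(y_Q+\xi_\ell)\,d\mu_Q+\int(f-g)\,d\hat\mu-o(1).
\]

\textit{Step 2:} Energy. Regular points of different blocks are at distance at least $\delta/\ell=e^{-T}\ell^{-2}$. Hence
\[
I(\mu')\le\sum_{Q\text{ good}}I(\mu_Q)+\iint\min(|x-y|^{-\beta},e^{\beta\ell})\,d\hat\mu\,d\hat\mu+\iint_{e^{-T}\ell^{-2}\le|x-y|\le e^{-\ell}}\frac{d\hat\mu\,d\hat\mu}{|x-y|^\beta}.
\]
The distances in the last term are much larger than the side of a cell. By \eqref{eq:dom} and Lemma~\ref{lem:cells}, its expectation is at most
\[
(\log\ell)^C\sum_{\ell-2\le j\le t-\ell/2}\rho_t(j)^{-3/2}\le(\log\ell)^C\ell^{-1/2}.
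\]
The middle term has a continuous kernel. By Proposition~\ref{prop:lln}, it converges as $t\to\infty$ to a quantity that is at most $I(w'_\ell\cM^A)$.

\textit{Step 3:} Conclusion. We test $V_t(f)$ with $\eps_\ell\mu'$. Since $\eps_\ell^2\le\eps_\ell$, the terms involving a single block add up to at least $\eps_\ell S$. Proposition~\ref{prop:lln} gives the limits of $S$ and of $\int(f-g)\,d\hat\mu$.
\end{proof}

\begin{Prop}[Upper bound]\label{prop:upper}
Suppose that $\fc<\infty$. For $f\in C(D)$, $A\ge1$, $\sigma>0$ and a deterministic finite measure $\nu$ on $D$,
\[
V(Y_t+f,D\setminus B_A)\le\frac12I_\sigma(\nu)+\frac\fc\gamma\int e^{\gamma(f-U^\nu_\sigma)}\,d\cM^{A+1}+o(1).
\]
\end{Prop}

\begin{proof}
\textit{Step 1:} Decoupling the blocks. Set $g_0:=f-U^\nu_\sigma$ and $\eta_t:=G_\sigma(0)(\sqrt d\,\delta)^\beta$, which tends to zero as $t\to\infty$. The kernel $|x|^{-\beta}-G_\sigma(x)$ is nonnegative, and it is at least $(1-\eta_t)|x|^{-\beta}$ for $|x|\le\sqrt d\,\delta$. Assign each point of $D$ to one block containing it, and let $\mu|_Q$ denote the corresponding restriction of a measure $\mu$. Positive definiteness of $G_\sigma$ gives
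\[
\tfrac12I(\mu)\ge\int U^\nu_\sigma\,d\mu-\tfrac12I_\sigma(\nu)+\tfrac{1-\eta_t}2\sum_QI(\mu|_Q).
\]
Therefore
\[
V(Y_t+f,D\setminus B_A)\le\tfrac12I_\sigma(\nu)+(1-\eta_t)^{-1}\sum_QV\big(Y_t+g_0,(Q\cap D)\setminus B_A\big).
\]

\textit{Step 2:} Exceptional cells. We use the notions of Lemma~\ref{lem:cells} with $Z=Y$ and $b=\|g_0\|$. Outside $B_A$ we have $Y_t+g_0\le A+b$. By Lemma~\ref{lem:var}, removing the exceptional cells lowers the last sum by at most $C(A+b)^2e^{-\beta t}$ times their number. This is $o(1)$. By the same lemma, we may also remove all points where $Y_t+g_0<0$.

\textit{Step 3:} Comparison with the local problems. Fix $\eta>0$, and define $y_Q$, good blocks and $S$ with $g=g_0+\eta$ and with $A+1$ in place of $A$. Let $x\in Q$ be a remaining point. Then $Y(x)\in\cA_{2L,b}$ and the cell of $x$ is not exceptional. So $x$ is regular and $Y_T(x)\in[-\ell/2,-2\ell^{1/4}]$. For large $\ell$ and then large $t$, \eqref{eq:flat} and \eqref{eq:concat} imply that $Q$ is good and
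\[
y_Q\in\Delta,\qquad x\in E_Q(y_Q),\qquad Y_t(x)+g_0(x)\le y_Q+\xi_\ell(x).
\]
The remaining sum is thus at most $S$. By Proposition~\ref{prop:lln},
\[
S\le\frac\fc\gamma e^{\gamma\eta}\int e^{\gamma g_0}\,d\cM^{A+1}+o(1).
\]
Since $\eta$ is arbitrary, the claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

\textit{Step 1:} The constants $\fc$ and $\fc'$ are positive and finite. By Proposition~\ref{prop:barrier}, $\E V_t(0)$ is bounded. Since $\E\cM^1(D)=1$ and $\E I(\cM^1)<\infty$, there is no constant $C$ for which
\begin{equation}\label{eq:absurd}
V_t(0)\ge n\,\cM^1(D)-C\,I(\cM^1)-o(1)\qquad\text{for every }n\ge1 .
\end{equation}
We apply Proposition~\ref{prop:lower} with $f=0$ and $A=1$.
\begin{itemize}
\item If $\fc'=\infty$, the choice $g=-n$ and $\eps_\ell=e^{\gamma n}/\fc'_\ell$ gives \eqref{eq:absurd}. So $\fc'<\infty$.
\item If $\fc=\infty$, the choice $g=0$ and $\eps_\ell=1$ gives \eqref{eq:absurd}. So $\fc<\infty$.
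\item If $\fc=0$, Proposition~\ref{prop:upper} with $\nu=0$ and the first assertion of Proposition~\ref{prop:barrier} show that $V_t(1)\to0$ in probability. This contradicts the other two assertions of Proposition~\ref{prop:barrier}. So $\fc>0$.
\item If $\fc'=0$, a large constant $g$ and $\eps_\ell=1$ give \eqref{eq:absurd}, because $\fc>0$. So $\fc'>0$.
\end{itemize}
We define $J^A_f$, $\cV^A$ and $\cV$ with this value of $\fc$.

\textit{Step 2:} Lower limit. Fix deterministic $f,g_0\in C(D)$, and set $\nu:=\fc e^{\gamma g_0}\cM^A$ and $\kappa:=\fc/\fc'$. Apply Proposition~\ref{prop:lower} with $g=g_0+\gamma^{-1}\log\kappa$ and $\eps_\ell=1$. Then $w'_\ell\cM^A$ tends to $\nu$, and
\[
V_t(f)\ge\int(f-g_0)\,d\nu-\frac12I(\nu)+\frac{\kappa-\log\kappa}\gamma\,\nu(D)-o(1)\ge J^A_f(\nu)-o(1),
\]
because $\kappa-\log\kappa\ge1$.

The function $f-U^{\mu^A}$ is an $\cM^A$-almost everywhere limit of continuous functions that are uniformly bounded from above. By dominated convergence, the supremum of $J^A_f(\nu)$ over $g_0$ in a countable dense subset of $C(D)$ is therefore $\cV^A(f)$. Hence
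\begin{equation}\label{eq:liminf}
V_t(f)\ge\cV^A(f)-o(1)\qquad\text{for every }A .
\end{equation}
It follows that $\E\cV(0)\le\liminf_t\E V_t(0)<\infty$. Lemma~\ref{lem:limit} now proves the first item of the theorem.

\textit{Step 3:} Upper limit. The bound in Proposition~\ref{prop:upper} is weakly continuous in $\nu$. Its infimum over integers $\sigma$ and a countable dense family of deterministic measures thus equals its infimum over integers $\sigma$ and all $\nu$. Taking $\nu=\mu^{A+1}$ and $\sigma\to\infty$, we see from Lemma~\ref{lem:finiteA} that this infimum is at most $\cV^{A+1}(f)$. Hence
\[
V_t(f)\le\cV(f)+V(Y_t+f,B_A)+o(1).
\]
By Proposition~\ref{prop:barrier}, we can let $A\to\infty$. Together with \eqref{eq:liminf}, this gives $V_t(f)\to\cV(f)$ in probability for every deterministic $f$.

\textit{Step 4:} Convergence of the pressure. Let $f_t$ and $f$ be as in the second item. Every sequence of times tending to infinity has a subsequence along which, almost surely, $\|f_t-f\|\to0$ and $V_t\to\cV$ on a countable dense subset of $C(D)$. We work along this subsequence. The functions $V_t$ are nondecreasing, and $\cV$ is continuous by \eqref{eq:deriv}. Therefore $V_t(h_t)\to\cV(h)$ whenever $h_t\to h$ uniformly. Since $V_t(f_t)=\frac12I(\mu_t)$, this proves \eqref{eq:energy}.

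For $\phi\in C(D)$ and $\eps\in\R$, we have $\eps\int\phi\,d\mu_t\le V_t(f_t+\eps\phi)-V_t(f_t)$. By \eqref{eq:deriv},
\[
\limsup_t\ \eps\int\phi\,d\mu_t\le\frac1\gamma\int(e^{\gamma\eps\phi}-1)\,d\mu_f .
\]
Dividing by $|\eps|$ and letting $\eps\to0$ from both sides gives $\int\phi\,d\mu_t\to\int\phi\,d\mu_f$.

\textit{Step 5:} Fixed load. By \eqref{eq:deriv}, the convex function $a\mapsto\cV(f-a)$ is differentiable with derivative $-F_\infty(a)$, where $F_\infty(a):=\mu_{f-a}(D)$. So $F_\infty$ is continuous and nonincreasing. It tends to $0$ as $a\to\infty$, because $\cV\ge0$. It tends to $\infty$ as $a\to-\infty$, because $\cV(f-a)\ge J^A_{f-a}(n\cM^A)$ for all $n$ and $A$, and $\cM\ne0$.

Suppose that $F_\infty(a)=F_\infty(a')$. The measures $\mu=\mu_{f-a}$ and $\mu'=\mu_{f-a'}$ then have equal masses, so \eqref{eq:unique} holds with $U^\mu+a$ and $U^{\mu'}+a'$ in place of $U^\mu$ and $U^{\mu'}$. Hence $\mu=\mu'$, and \eqref{eq:liouville} forces $a=a'$. Thus $F_\infty$ is a decreasing bijection from $\R$ onto $(0,\infty)$.

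The mass of $\mu[Y_t+f-a]$ is nonincreasing in $a$, by convexity of $V_t$. Along the subsequences of Step 4, it converges to $F_\infty(a)$ for every $a$. It follows that $a_t(F)-m_t\to F_\infty^{-1}(F)=a(F)$. The second item, applied to $f_t=f-a_t(F)+m_t$, gives the convergence of the pressure.

\textit{Step 6:} Properties of the limit. The measure $\mu_f$ is equivalent to $\cM$. By Lemma~\ref{lem:chaos}, it has full support and is carried by the points that satisfy \eqref{eq:thick}. At a typical point of the Gaussian multiplicative chaos of parameter $\gamma$, the process $X_r(x)-\gamma r$ is a Brownian motion, and so it is unbounded above. The two measures are therefore singular.

Since $I(\mu_f)<\infty$, the measure $\mu_f$ does not charge sets of dimension less than $\beta$. Conversely, fix $\alpha\in(0,\gamma)$. By Lemma~\ref{lem:disc}, the expected number of grid cubes of side $e^{-n}$ meeting $D$ on which $X_n$ reaches $\alpha n$ is at most $Ce^{(d-\alpha^2/2)n}$. So the points that satisfy \eqref{eq:thick} form a set of dimension at most $d-\alpha^2/2$. This bound tends to $\beta$ as $\alpha\uparrow\gamma$. \qed

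\section{Appendix}

\subsection{Proof of Lemma \ref{lem:disc}}\label{sec:disc}

\textit{Step 1:} Removing a polynomial weight. Fix $p>4(d+1)$ and deterministic points $y_1,y_2$, and write $\mathbf Z=(Z^1(y_1),Z^2(y_2))$. We claim that for all $n'$ and $x$,
\begin{equation}\label{eq:weight}
\E\big[(1+O_{n'}(x))^p\,\one\{\mathbf Z\in\cA\}\big]\le C_p\,\Pro(\mathbf Z\in\cA^{+1}).
\end{equation}
For integers $0\le i\le n'$, let $r_i:=(n'-i-1)_+$ and
\[
\Gamma_i:=e^{-(n'-i)}\sup\big\{|\nabla(X_r-X_{r_i})(w)|:\ r\in[r_i,r_i+1],\ |w-x|\le de^{-(n'-i)}\big\}.
\]
Then $O_{n'}(x)\le\sum_ie^{-i}\Gamma_i$. By Jensen's inequality, it suffices to prove \eqref{eq:weight} with the weight $\Gamma_i^p$, uniformly in $i$.

After rescaling, $\Gamma_i$ is bounded by the supremum of a Gaussian field $\Xi$ on a fixed bounded convex subset of $\R^{d+1}$. This field vanishes at the initial time and satisfies $\E|\Xi(\zeta)-\Xi(\zeta')|^2\le C|\zeta-\zeta'|$. The Garsia--Rodemich--Rumsey inequality \cite{GRR} gives
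\[
\Gamma_i^p\le C_p\iint\frac{|\Xi(\zeta)-\Xi(\zeta')|^p}{|\zeta-\zeta'|^{p/2}}\,d\zeta\,d\zeta' .
\]
It therefore suffices to treat a weight $|N|^p$, where $N$ is a centered Gaussian variable of variance at most one that is linear in the noise on $[r_i,r_i+1]$. We have $|N|^p\le C_p(e^N+e^{-N})$. Tilting by $e^{\pm N}$ shifts $Z^k_r(y_k)$ by $\pm\operatorname{Cov}(N,Z^k_r(y_k))$. This covariance has modulus at most one, since the noise on $[r_i,r_i+1]$ contributes at most one to the variance of $Z^k_r(y_k)$. This proves \eqref{eq:weight}.

\textit{Step 2:} Averaging over the cubes. Let $x_i$ be the center of $q_i$. On $q_i$, the gradient of $Z^i_r$ is at most $2e^nO_n(x_i)$ for all $r\le n$. Suppose that some pair of points of $q_1\times q_2$ has its paths in $\cA$. Then the pairs whose paths lie in $\cA^{+1}$ fill a fraction at least $c\prod_i(1+O_n(x_i))^{-d}$ of $q_1\times q_2$. The indicator in the lemma is thus at most
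\[
C\prod_{i=1}^2(1+O_n(x_i))^d\ \frac1{|q_1||q_2|}\int_{q_1}\int_{q_2}\one\{(Z^1(y_1),Z^2(y_2))\in\cA^{+1}\}\,dy_2\,dy_1 .
\]
Multiply by $1+O_{n'}(x)$, and bound the product of the three weights by the sum of the $p$-th powers of $1+O_{n'}(x)$, $1+O_n(x_1)$ and $1+O_n(x_2)$. Applying \eqref{eq:weight} to $\cA^{+1}$ completes the proof. \qed

\subsection{Comparison with the Gaussian free field}\label{sec:gff}

Let $d=2$ and let $\varphi$ be radial. Let $h$ be a Gaussian free field on a domain containing a neighborhood of $D$, normalized so that its covariance is $-\log|x-y|$ plus a smooth function. The covariance of $X_\infty$ has the same form.

Theorem A of \cite{JSW} concerns two centered Gaussian fields in a local Sobolev space whose covariances are locally integrable and differ by an element of $H^{d+\eps}_{\mathrm{loc}}$. It states that, on any relatively compact subdomain, they can be coupled so as to differ by a H\"older continuous function. We may thus write $h=X_\infty+f$ near $D$, with $f$ random and continuous. The fields $X_t+f$ converge to $h$ as distributions, and Theorem~\ref{thm:main} applies to them.

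\begin{thebibliography}{99}
\bibitem{Aidekon} E. A\"id\'ekon. Convergence in law of the minimum of a branching random walk. \emph{Ann. Probab.} 41, 2013.
\bibitem{Barber} J. R. Barber. Bounds on the electrical resistance between contacting elastic rough bodies. \emph{Proc. R. Soc. A} 459, 2003.
\bibitem{BK} J. D. Biggins and A. E. Kyprianou. Measure change in multitype branching. \emph{Adv. Appl. Probab.} 36, 2004.
\bibitem{Bramson} M. Bramson. Maximal displacement of branching Brownian motion. \emph{Comm. Pure Appl. Math.} 31, 1978.
\bibitem{BDZ} M. Bramson, J. Ding and O. Zeitouni. Convergence in law of the maximum of the two-dimensional discrete Gaussian free field. \emph{Comm. Pure Appl. Math.} 69, 2016.
\bibitem{CafM} L. A. Caffarelli and A. Mellet. Random homogenization of fractional obstacle problems. arXiv:0711.2266.
\bibitem{CDBJ} M. Ciavarella, G. Demelio, J. R. Barber and Y. H. Jang. Linear elastic contact of the Weierstrass profile. \emph{Proc. R. Soc. A} 456, 2000.
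\bibitem{CM} D. Cioranescu and F. Murat. Un terme \'etrange venu d'ailleurs. In \emph{Coll\`ege de France Seminar}, vol. II. Pitman, 1982.
\bibitem{DFZ} F. Deangelis, M. Focardi and C. I. Zeppieri. Stochastic homogenization of fractional obstacle problems. arXiv:2604.09896.
\bibitem{DDDF} J. Ding, J. Dub\'edat, A. Dunlap and H. Falconet. Tightness of Liouville first passage percolation for $\gamma\in(0,2)$. \emph{Publ. Math. IH\'ES} 132, 2020.
\bibitem{DRSV} B. Duplantier, R. Rhodes, S. Sheffield and V. Vargas. Critical Gaussian multiplicative chaos: convergence of the derivative martingale. \emph{Ann. Probab.} 42, 2014.
\bibitem{Focardi} M. Focardi. Homogenization of random fractional obstacle problems via $\Gamma$-convergence. arXiv:0902.2683.
\bibitem{GRR} A. M. Garsia, E. Rodemich and H. Rumsey. A real variable lemma and the continuity of paths of some Gaussian processes. \emph{Indiana Univ. Math. J.} 20, 1970.
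\bibitem{GW} J. A. Greenwood and J. B. P. Williamson. Contact of nominally flat surfaces. \emph{Proc. R. Soc. A} 295, 1966.
\bibitem{Johnson} K. L. Johnson. \emph{Contact Mechanics}. Cambridge University Press, 1985.
\bibitem{JSW} J. Junnila, E. Saksman and C. Webb. Decompositions of log-correlated fields with applications. \emph{Ann. Appl. Probab.} 29, 2019.
\bibitem{KS} I. Karatzas and S. E. Shreve. \emph{Brownian Motion and Stochastic Calculus}. Springer, second edition, 1991.
\bibitem{Landkof} N. S. Landkof. \emph{Foundations of Modern Potential Theory}. Springer, 1972.
\bibitem{Madaule} T. Madaule. Maximum of a log-correlated Gaussian field. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 51, 2015.
\bibitem{PHC} A. Papangelo, N. Hoffmann and M. Ciavarella. Load-separation curves for the contact of self-affine rough surfaces. \emph{Sci. Rep.} 7:6900, 2017.
\bibitem{Persson05} B. N. J. Persson. Influence of frozen capillary waves on contact mechanics. arXiv:cond-mat/0512604.
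\bibitem{Persson06} B. N. J. Persson. Contact mechanics for randomly rough surfaces. \emph{Surf. Sci. Rep.} 61, 2006.
\bibitem{Persson07} B. N. J. Persson. Contact mechanics: relation between interfacial separation and load. arXiv:0706.2762.
\end{thebibliography}

\end{document}
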